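\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem*{theorem}{Main Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title{Existence of chaotic vortex motions for the two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

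\begin{document}

\begin{abstract}
We prove that the unforced incompressible Euler equations have a Smale horseshoe in their phase space on every flat two-dimensional torus and, modulo rotations, on the plane. In particular they have compact invariant sets of positive topological entropy. Chaos of this kind was known on manifolds of high dimension with specially designed metrics. Our solutions exist for all times, conserve energy and are piecewise analytic: they consist of finitely many convex vortex patches, each bounded by a vortex sheet. The proof extends the desingularization method of Hmidi and Mateu from rigid motions to general trajectories. The sheets make every deformation of the vortex cores hyperbolic, so the contour equations reduce exactly to a finite-dimensional system, in which we find a transverse homoclinic orbit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
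We study the long-time behavior of a homogeneous ideal fluid on a surface $\cS$, which is either the plane or a flat two-dimensional torus. The velocity $u$ and the pressure $P$ satisfy
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\partial_tu+\operatorname{div}(u\otimes u)+\nabla P=0,\qquad (t,x)\in\RR\times\cS,\\
\operatorname{div}u=0,
\end{array}\right.
\end{equation}
and $\omega=\partial_1u_2-\partial_2u_1$ is the vorticity. We ask whether \eqref{euler} is chaotic as a dynamical system: is there a compact set of velocity fields, invariant under the evolution, on which the topological entropy is positive? The question concerns the field itself. It is different from that of chaotic particle paths, which can occur in a time-periodic flow.

A positive answer has long been expected. Arnold \cite{Arnold} found negative sectional curvatures on the group of area-preserving diffeomorphisms of the torus, which suggests exponential instability of the motion. For point vortices, chaos was established by Ziglin \cite{Ziglin} and by Koiller and Carvalho \cite{KC}. However, the approximation theorem of Marchioro and Pulvirenti \cite{MP} connects that model with \eqref{euler} on bounded time intervals, and this says nothing about entropy. For the Euler equations themselves, the closest result is due to Torres de Lizaur \cite{TdL}. Building on an embedding theorem of Tao \cite{Tao}, he constructed finite-dimensional invariant families of smooth solutions with chaotic dynamics. His fluid fills a manifold of high dimension whose metric is designed to produce the prescribed dynamics. To our knowledge, no invariant set of positive entropy has been obtained on a flat torus of dimension two or three, or for compactly supported vorticity in the plane, even among piecewise smooth solutions.

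Much more is known about regular motions. Hmidi and Mateu \cite{HM} obtained rotating and translating pairs of patches from pairs of point vortices. They write the contour equation near a small disc, where the symmetry of the disc cancels the singular term. The linearized operator is invertible on the Fourier modes of order at least two, which determines the shape, and the speed of the pair is adjusted to remove the first mode. This scheme has since been applied to general nondegenerate equilibria \cite{HW}, to vortex sheets \cite{CQZ,Cuba} and to patches with many holes \cite{BCGHM,XZ}. Beyond rigid motions, the neutral waves carried by the boundary of a patch create small divisors. These have been overcome by KAM and Nash--Moser methods for leapfrogging \cite{HHM,GHH} and for quasi-periodic patches \cite{BHM}. See also \cite{FHM} for periodic motions near dipoles, \cite{CF} for explicit quasi-periodic flows on the torus, and the survey \cite{Garcia}. All these motions are periodic or quasi-periodic in a suitable frame. A chaotic motion has no discrete set of frequencies that one could keep away from resonance.

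We remove the neutral waves by changing the vortex core. Call \emph{coated patch} a vorticity of the form
\[
2\,\mathbf 1_D+\big(\text{a measure on $\partial D$ with analytic density}\big),
\]
where $D$ is a strictly convex bounded domain with analytic boundary. By a \emph{horseshoe flow} we mean a flow topologically conjugate to a suspension of the full shift on $\{0,1\}^{\ZZ}$ under a continuous positive roof function.

\begin{theorem}
Let $\cS$ be a flat two-dimensional torus or the plane. There exist a weak-$*$ compact set $\cK$ of measures and a continuous flow on $\cK$, every orbit of which is the vorticity of a weak solution of \eqref{euler} on $\RR\times\cS$ satisfying the local energy equality, with the following properties.
\begin{enumerate}[(i)]
\item Case of the torus. Each element of $\cK$ is a sum of four coated patches with disjoint supports, and the flow on $\cK$ is a horseshoe flow.
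\item Case of the plane. Each element of $\cK$ is a sum of two coated patches with disjoint supports contained in a fixed disc. The rotations about the origin preserve $\cK$ and commute with the flow, and the induced flow on $\cK/SO(2)$ is a horseshoe flow.
\end{enumerate}
In both cases the flow on $\cK$ has positive topological entropy.
\end{theorem}

\begin{remark}
In both cases a weak vortex revolves around a strong one. The symbol $0$ stands for one period spent at an almost constant distance, and the symbol $1$ for an excursion away from the strong vortex. Every bi-infinite sequence of these two events occurs. On the torus, $\cK$ therefore contains a dense orbit, homoclinic orbits, and periodic orbits whose number grows exponentially with the period. By compactness, the weak-$*$ topology on $\cK$ is also the $L^2_{\rm loc}$ topology of the velocities.
\end{remark}

\begin{remark}
Solutions on $\cS$ are also solutions on the product of $\cS$ with circles. Hence the Euler equations have a horseshoe on $\RR^n/\ZZ^n$ for every $n\ge2$.
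\end{remark}

\begin{remark}
The velocity is bounded, and analytic up to the boundary on each side of the contours, but its tangential component jumps across them. The sheets are essential to the proof, and they make the solutions unstable. We make no claim about chaos for smooth solutions or for bounded vorticity.
\end{remark}

Let us outline the argument. The building block is a disc in rigid rotation inside a fluid at rest,
\begin{equation}\label{core}
u(x)=(x-z)^\perp\,\mathbf 1_{\{|x-z|<r\}}.
\end{equation}
Any family of disjoint discs of this type is a steady solution. We give them circulations and velocities of a small order $\delta$, so that they move on the time scale $1/\delta$. The linearized contour equation of \eqref{core} has, on the Fourier mode $m\ge1$, the eigenvalues
\[
-\tfrac i2(m-1)\pm\tfrac12\sqrt{m^2-1}.
\]
They vanish for $m=1$ and lie off the imaginary axis for all $m\ge2$. We thus recover the splitting of \cite{HM} in a stronger form. The linearized operator on the modes $m\ge2$ is now invertible on \emph{all bounded functions of time}, with a gain of one derivative. The shapes can be solved for along any slow motion of the centers, and the role of the implicit function theorem is played by the center manifold theorem. The first mode, which fixes the speed in \cite{HM}, becomes a differential equation for the centers. After rescaling, this equation extends regularly to $\delta=0$, where it describes rigid discs in a potential flow. For the configurations we use, it extends further to zero radius. There we detect a transverse homoclinic orbit by Melnikov's method, and transversality carries it back to \eqref{euler}.

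Besides \cite{HM}, we borrow several ideas. The Kelvin--Helmholtz instability makes the vortex sheet equation elliptic in space-time. Duchon and Robert \cite{DR} used this to construct global solutions, and Lebeau \cite{Lebeau} and Wu \cite{Wu} used it to prove regularity. Center manifolds for ill-posed elliptic evolutions go back to Kirchg\"assner \cite{Kirch}. The linear stability analysis of circular sheets is classical \cite{MT}, and uniform cores bounded by a sheet appear in the steady rings of Meyer and Seis \cite{MS}. The dynamics of two rigid cylinders with circulation is studied in \cite{BMR}.

Section \ref{sec-prelim} collects the function spaces and two results from dynamical systems. The contour equations and the rigid disc model are set up in Section \ref{sec-models}. Section \ref{sec-slow} reduces the former to a perturbation of the latter, for any number of vortices. The Main Theorem is proved in Section \ref{sec-chaos}.

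\medskip
\noindent{\bf Notation.} We identify $\RR^2$ with $\CC$ and write $w=e^{i\theta}$ for a point of the unit circle $\TT$. The operators $|D|$ and $\mathbf H$ multiply $w^m$ by $|m|$ and by $-i\operatorname{sgn}m$. The projection on negative frequencies is $\Pi_-$, so that $\Pi_-f=\frac12(f-i\mathbf Hf)$ when $f$ has zero mean. The mean of $f$ on $\TT$ is $\langle f\rangle$.

\section{Preliminaries and background}\label{sec-prelim}

For $f=\sum f_mw^m$ set
\[
\|f\|_Y=\sup_m\,(1+|m|)^2e^{|m|}|f_m|,\qquad \|f\|_X=\sup_m\,(1+|m|)^3e^{|m|}|f_m|,
\]
and let $Y$ and $X$ be the completions of the trigonometric polynomials in these norms. Their elements are analytic on $\TT$. Both spaces are algebras, because for $s>1$
\begin{equation}\label{conv}
\sum_{a+b=m}(1+|a|)^{-s}(1+|b|)^{-s}\le C_s(1+|m|)^{-s}.
\end{equation}
We denote by $X_*$ and $Y_*$ the subspaces of real functions with $f_0=f_{\pm1}=0$. Supremum norms are chosen because they give maximal regularity for continuous functions of time, as in \cite{DPG}. For maps between Banach spaces, analytic means real analytic.

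\begin{lemma}\label{lem-cauchy}
For $\phi$ close in $X$ to the identity map of $\TT$, and $f\in Y$, the functions
\[
{\rm p.v.}\int_\TT\frac{f(\xi)}{\phi(\xi)-\phi(w)}\,d\xi
\qquad\text{and}\qquad
\int_\TT\frac{\ov{\phi(\xi)}-\ov{\phi(w)}}{\phi(\xi)-\phi(w)}\,\phi'(\xi)\,d\xi
\]
belong to $Y$ and depend analytically on $(\phi,f)$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the completion of the polynomials $g=\sum g_{ab}w^a\xi^b$, $a,b\in\ZZ$, in the norm
\[
\|g\|_{\mathcal B}=\sup_m\,(1+|m|)^2e^{|m|}\sum_{a+b=m}|g_{ab}|.
\]
It is an algebra by \eqref{conv}, and it contains $f(w)$ and $f(\xi)$ for $f\in Y$. The quotient $(\xi^n-w^n)/(\xi-w)$ is, up to sign, a sum of $|n|$ monomials of total degree $n-1$. Hence
\[
\phi\mapsto\frac{\phi(\xi)-\phi(w)}{\xi-w}
\]
is a bounded linear map from $X$ to $\mathcal B$. Its value at the identity is $1$, so its reciprocal is an analytic function of $\phi$ near the identity. Both integrals are therefore of the form ${\rm p.v.}\int_\TT g(w,\xi)(\xi-w)^{-1}d\xi$, with $g\in\mathcal B$ analytic in $(\phi,f)$. This last operator sends $w^a\xi^b$ to $\pm i\pi w^{a+b}$, so it is bounded from $\mathcal B$ to $Y$.
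\end{proof}

Next we recall the global center manifold theorem of Vanderbauwhede and Iooss \cite{VI}. Let $A_c$ be a linear map of a finite-dimensional space $\mathbb E$ with purely imaginary spectrum. Let $\mathbb X\hookrightarrow\mathbb Y$ be Banach spaces, and let $A:\mathbb X\to\mathbb Y$ be linear and bounded. We assume the following.
\begin{itemize}
\item[(H)] There is $K_0$ such that, for all $\beta\in[0,\frac12]$ and all $f\in C(\RR;\mathbb Y)$ with $\|f(t)\|_{\mathbb Y}\le e^{\beta|t|}$, the equation $\dot v=Av+f$ has exactly one solution $v\in C(\RR;\mathbb X)\cap C^1(\RR;\mathbb Y)$ with $\|v(t)\|_{\mathbb X}=O(e^{\beta|t|})$, and this solution satisfies $\|v(t)\|_{\mathbb X}\le K_0e^{\beta|t|}$.
\end{itemize}

\begin{lemma}[\cite{VI}]\label{lem-center}
Assume {\rm(H)} and let $k\ge1$. There exists $\ell>0$ with the following property. Let $g=(g_c,g_h):\mathbb E\times\mathbb X\to\mathbb E\times\mathbb Y$ be bounded and Lipschitz with constant less than $\ell$. Suppose that $g$ is $C^k$ with bounded derivatives on $\{\|v\|_{\mathbb X}<\varrho\}$ for some $\varrho>K_0\sup\|g_h\|$. Then there is a $C^k$ map $\Psi:\mathbb E\to\mathbb X$, with $\|\Psi\|\le K_0\sup\|g_h\|$, such that the solutions on $\RR$ of
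\[
\dot c=A_cc+g_c(c,v),\qquad \dot v=Av+g_h(c,v)
\]
with $v$ bounded in $\mathbb X$ are exactly the curves $(c,\Psi(c))$ with $\dot c=A_cc+g_c(c,\Psi(c))$.
\end{lemma}

We shall also use the homoclinic theorem of Smale and Shilnikov, together with the stability of transverse intersections.

\begin{lemma}[\cite{Smale,Shil}]\label{lem-smale}
Suppose that a $C^2$ vector field on a three-dimensional manifold has a hyperbolic periodic orbit with a transverse homoclinic orbit. Then every neighborhood of these two orbits contains a compact invariant set carrying a horseshoe flow. Every $C^2$ vector field which is $C^1$ close enough to the given one on this neighborhood again has two such orbits in it.
\end{lemma}

\section{Coated patches and rigid disc models}\label{sec-models}

\subsection{Contour equations}
In the plane put $\cG(x)=\log|x|$ and $\alpha=0$. On a torus of area $|\cS|$, let $\cG$ be an even periodic function on $\CC$ with $\Delta\cG=2\pi(\delta_{x=0}-1/|\cS|)$ on $\cS$, and put $\alpha=\pi/(2|\cS|)$. In both cases
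\begin{equation}\label{green}
\cG(x)=\cG_0(x)-\alpha|x|^2,
\end{equation}
where $\cG_0$ is harmonic away from the periods and $\cG_0-\log|x|$ is harmonic near $0$. The velocity and the normalized energy of a vorticity $\omega$ are
\[
u=\frac1{2\pi}\nabla^\perp\cG*\omega,\qquad \cE(\omega)=-\frac1{8\pi^2}\iint\cG(x-x')\,d\omega(x)\,d\omega(x').
\]

Fix radii $r_1,\dots,r_N>0$ and real numbers $\kappa_1,\dots,\kappa_N$, with $\sum\kappa_j=0$ on the torus. Let $\delta$ be a small parameter. The unknowns are $z_j,p_j\in\CC$ and $v_j=(h_j,\chi_j)\in X_*^2$. We set
\begin{equation}\label{ansatz}
\begin{aligned}
x_j&=z_j+R_jw,& R_j&=\sqrt{r_j^2+2r_jh_j},\\
\gamma_j&=-r_j^2+\delta\kappa_j+r_j\partial_\theta\psi_j,\qquad& \psi_j&=-2\Re(\ov{p_j}\,w)+\chi_j.
\end{aligned}
\end{equation}
The curve $x_j$ bounds a domain $D_j$ of area $\pi r_j^2$. The vorticity is $\omega=\sum\omega_j$, where
\[
\int f\,d\omega_j=2\int_{D_j}f\,dx+\int_0^{2\pi}f(x_j)\,\gamma_j\,d\theta.
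\]
Thus $\omega_j$ has total mass $2\pi\delta\kappa_j$. We write $y=(\delta,p,v)$. For $y=0$ each $\omega_j$ is the vorticity of a core \eqref{core}.

The measure $\omega_j$ determines $z_j$ as a point of $\cS$. Indeed
\begin{equation}\label{median}
\int_{D_j}\frac{x-z_j}{|x-z_j|}\,dx=\frac12\int_0^{2\pi}R_j^2\,w\,d\theta=0,
\end{equation}
so $z_j$ is the unique minimum of the strictly convex function $z\mapsto\int_{D_j}|x-z|\,dx$. It then determines $h_j$, $p_j$ and $\chi_j$ as well.

Let $u^+$ and $u^-$ be the outer and inner traces of $u$ on $\partial D_j$, and let $U_j$ be their average. The jump relation reads $u^+-u^-=\gamma_j\partial_\theta x_j/|\partial_\theta x_j|^2$. The contour equations are
\begin{equation}\label{contour}
\Im\big\{\ov{(U_j-\partial_tx_j)}\,\partial_\theta x_j\big\}=0,\qquad
r_j\partial_t\psi_j=-\gamma_jT_j+\langle\gamma_jT_j\rangle,
\end{equation}
where
\[
T_j=|\partial_\theta x_j|^{-2}\Re\big\{\ov{(U_j-\partial_tx_j)}\,\partial_\theta x_j\big\}.
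\]
By a solution we mean that $z$ and $p$ are $C^1$ in time, that $h_j$ and $\chi_j$ are continuous in $X_*$ and $C^1$ in $Y_*$, and that the closed domains remain embedded and disjoint in $\cS$.

\begin{lemma}\label{lem-weak}
A solution of \eqref{contour} gives a weak solution of \eqref{euler} which satisfies the local energy equality and conserves $\cE$. For every smooth function $f$,
\begin{equation}\label{transport}
\frac d{dt}\int f\,d\omega_j=\int u\cdot\nabla f\,d\omega_j,
\end{equation}
where $u$ stands for $U_j$ on $\partial D_j$. In the plane, $\int x\,d\omega$ and $\int|x|^2d\omega$ are also conserved.
\end{lemma}

\begin{proof}
On each side of the contours, $u$ is $C^1$ in $(t,x)$ up to the boundary and has constant vorticity. Hence $a=\partial_tu+u\cdot\nabla u$ is curl free there. By the first equation in \eqref{contour}, $u^\pm-\partial_tx_j$ is parallel to $\partial_\theta x_j$, and therefore
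\[
a^\pm\cdot\partial_\theta x_j=\partial_t\big(u^\pm\cdot\partial_\theta x_j\big)+\partial_\theta\big(\tfrac12|u^\pm|^2-u^\pm\cdot\partial_tx_j\big).
\]
Subtracting, we get $(a^+-a^-)\cdot\partial_\theta x_j=\partial_t\gamma_j+\partial_\theta(\gamma_jT_j)=0$. So $a$ is curl free on $\cS$ in the sense of distributions. Since the contours move with the fluid, $a=\partial_tu+\operatorname{div}(u\otimes u)$ in the same sense. On the torus $u$ has zero mean, and hence so has $a$. It follows that $a=-\nabla P$ with $P$ continuous.

The local energy equality holds on each side of the contours. It holds across them because they move with the fluid and $P$ is continuous. On the torus $2\pi\cE$ is the kinetic energy. In the plane it is the limit of
\[
\tfrac12\int_{|x|<\rho}|u|^2dx-\pi\Big(\delta\sum\kappa_j\Big)^2\log\rho
\]
as $\rho\to\infty$. The energy flux through $|x|=\rho$ tends to zero, since $P$ is bounded and the radial velocity is $O(\rho^{-2})$. Thus $\cE$ is conserved.

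Identity \eqref{transport} is the usual transport formula for the patch. For the sheet it follows from an integration by parts, as $\partial_tx_j+T_j\partial_\theta x_j=U_j$. The last two conservation laws follow from \eqref{transport} by symmetrizing the planar Biot--Savart kernel.
\end{proof}

\subsection{Moments and incident fields}\label{sec-moments}
Let $\cZ\subset\CC^N$ be a bounded open set whose closure consists of configurations of distinct points of $\cS$. Fix a compact neighborhood $\cZ'$ of $\ov\cZ$ and $d>0$ such that, for $z\in\cZ'$, the discs $B(z_j,4d)$ are embedded and disjoint in $\cS$. From now on $r_j\le r_*$, where $r_*\ll d$ will depend only on $\cS$ and $\cZ$. For $n\ge0$ define
\begin{equation}\label{moments}
M_{j,n}=\frac1{2\pi}\int(x-z_j)^nd\omega_j=\Big\langle\Big(\frac{2R_j^{n+2}}{n+2}+R_j^n\gamma_j\Big)w^n\Big\rangle,
\qquad \|M\|=\sum_{j,n}d^{-n}|M_{j,n}|.
\end{equation}
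Near $z_j$ we split $\ov u$ into the planar field of $\omega_j$ and an incident field,
\[
\ov u=W_j+V_j,\qquad W_j(x)=\frac1{2\pi i}\int\frac{d\omega_j(x')}{x-x'},\qquad V_j(x)=\sum_{n\ge0}b_{j,n}(x-z_j)^n.
\]

The vortices interact only through their moments. To see this, expand the harmonic function $\cG_0(x-x')$ in \eqref{green} around $x'=z_k$, after subtracting $\log|x-x'|$ if $k=j$. The term $\alpha|x-x'|^2$ is present only when $\omega$ has zero mass. It then contributes a constant velocity proportional to
\[
\frac1{2\pi}\int x\,d\omega=\sum_k(M_{k,0}z_k+M_{k,1}),
\]
and an energy proportional to the squared modulus of this quantity. Consequently $V_j$ is holomorphic in $B(z_j,d)$, real linear in $M$ and analytic in $z$, with
\begin{equation}\label{incident}
|b_{j,n}|\le Cd^{-n}\|M\|,
\end{equation}
where $C$ depends only on $\cS$, $\cZ'$ and $d$. In the same way,
\begin{equation}\label{split}
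\cE(\omega)=\sum_j\cE_0(\omega_j)+\cE_{\rm int}(z;M).
\end{equation}
Here $\cE_0$ is the energy computed with the kernel $\log|x-x'|$, and $\cE_{\rm int}$ is a bounded quadratic form in $M$ which is analytic in $z$.

Finally, take $f=x$ in \eqref{transport}. The contribution of $W_j$ vanishes by antisymmetry, and we obtain the exact balance of impulse
\begin{equation}\label{impulse}
\frac d{dt}\big(\delta\kappa_jz_j+M_{j,1}\big)=\sum_{n\ge0}\ov{b_{j,n}M_{j,n}}.
\end{equation}

\subsection{Rigid discs}
Given $z\in\cZ$ and $q\in\CC^N$, define moments $M^0$ by
\begin{equation}\label{rigidM}
M^0_{j,0}=\kappa_j,\qquad M^0_{j,1}=ir_j^2q_j,\qquad M^0_{j,n}=-ir_j^{2n}\,\ov{b^0_{j,n-1}}\quad(n\ge2),
\end{equation}
where $b^0$ denotes the coefficients of the incident fields generated by $M^0$. By \eqref{incident}, the last relation defines a linear map of $M^0$ of norm $O(r_*^4)$. Hence \eqref{rigidM} has a unique solution. It is analytic in $(z,q,\kappa,r_1^2,\dots,r_N^2)$, including at points where some radii vanish. The \emph{rigid disc system} is
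\begin{equation}\label{rigid}
\frac{dz_j}{d\tau}=q_j+\ov{b^0_{j,0}},\qquad
\frac{dq_j}{d\tau}=\frac{i\kappa_j}{r_j^2}\,q_j-\ov{b^0_{j,1}q_j}+\sum_{n\ge2}r_j^{2n-2}\,b^0_{j,n-1}\ov{b^0_{j,n}}.
\end{equation}
Physically it describes discs with the density of the fluid and circulations $2\pi\kappa_j$, and $q_j$ is the velocity of a disc relative to the incident flow. We associate with it the functions
\begin{equation}\label{rigidE}
E^0=\frac12\sum_j\Big(r_j^2|q_j|^2+\sum_{n\ge2}\frac{r_j^{2n}}n|b^0_{j,n-1}|^2\Big)+\cE_{\rm int}(z;M^0)
\end{equation}
and, in the plane,
\begin{equation}\label{rigidIL}
I^0=\sum_j\big(\kappa_jz_j+ir_j^2q_j\big),\qquad L^0=\sum_j\big(\kappa_j|z_j|^2-2r_j^2\Im(\ov{z_j}q_j)\big).
\end{equation}

\section{Existence of slow invariant manifolds}\label{sec-slow}

We first write \eqref{contour} as an evolution equation and compute its linearization at the steady states $y=0$. We then solve for the shapes in terms of $(z,p)$, and identify the remaining equation as a perturbation of \eqref{rigid}.

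\subsection{Regularity and linearization of the contour equations}
Define $A:X_*^2\to Y_*^2$ by
\[
A(h,\chi)=\Big(-\tfrac12\partial_\theta h-\mathbf Hh-\tfrac12|D|\chi,\ -\tfrac12|D|h-\tfrac12\partial_\theta\chi\Big).
\]
Let $\widehat M$ and $\widehat b$ be the linear parts of $M$ and $b$ with respect to $y$. From \eqref{moments},
\begin{equation}\label{linM}
\widehat M_{j,0}=\delta\kappa_j,\qquad
\widehat M_{j,n}=r_j^{n+1}\big\langle\big((2-n)h_j+\partial_\theta\psi_j\big)w^n\big\rangle\quad(n\ge1).
\end{equation}
In particular $\widehat M_{j,1}=ir_j^2p_j$. We also set
\begin{equation}\label{defF}
F_j=\Re\sum_{n\ge2}\frac{r_j^{n-1}}n\,\widehat b_{j,n-1}\,w^n.
\end{equation}

\begin{proposition}\label{prop-lin}
If $r_*$ is small enough, the following assertions hold.
\begin{enumerate}[(i)]
\item Near $\{z\in\cZ',\,y=0\}$ the system \eqref{contour} is equivalent to
\begin{equation}\label{evol}
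\dot z_j=p_j+\ov{\widehat b_{j,0}}+Q^z_j,\qquad \dot p_j=Q_j^p,\qquad \dot v_j=A(h_j,\chi_j-2F_j)+Q_j^v.
\end{equation}
The maps $Q_j^z,Q_j^p\in\CC$ and $Q_j^v\in Y_*^2$ are analytic in $(z,y)$ and are $O(\|y\|^2)$.
\item With a constant $C$ independent of the radii and of $\kappa$,
\[
|\widehat b_{j,0}|+\|F_j\|_X\le C\big(|\delta||\kappa|+r_*^2(|p|+\|v\|_X)\big).
\]
\item The operator $A$ satisfies {\rm(H)}.
\end{enumerate}
\end{proposition}

\begin{proof}
We omit the index $j$.

{\bf(i)} By the Cauchy--Pompeiu formula, with $\tilde x=x(\theta')$,
\[
\ov U=\frac1{2\pi i}\,{\rm p.v.}\int_0^{2\pi}\frac{\gamma(\theta')}{x-\tilde x}\,d\theta'
+\frac1{2\pi}\int_{\partial D}\frac{\ov{\tilde x}-\ov x}{\tilde x-x}\,d\tilde x+V(x).
\]
The first two terms are analytic with values in $Y$, by Lemma \ref{lem-cauchy} applied to $\phi=Rw/r$. So is the third, because its power series converges in the algebra $Y$ by \eqref{incident}. The first equation in \eqref{contour} reads
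\[
r\,\partial_th+\Im\big(\ov{\dot z}\,\partial_\theta x\big)=\Im\big(\ov U\,\partial_\theta x\big).
\]
The right-hand side has zero mean, since $u$ has no flux through $\partial D$. For $h=0$ the left-hand side is $r(\partial_th+\Xi)$, with $\Xi=\Re(\ov{\dot z}\,w)$. As a function of $(\dot z,\partial_th)$, this is an isomorphism from $\CC\times Y_*$ onto the real functions of zero mean in $Y$, and it remains one for small $h$. So $(\dot z,\partial_th)$ is an analytic function of $(z,y)$. The second equation in \eqref{contour} then gives $(\dot p,\partial_t\chi)\in\CC\times Y_*$ as an analytic function of $(z,y)$.

To linearize, let $Z=W^+(x)\,\partial_\theta x$, where $W^+$ is the outer trace of $W$. This function vanishes for $y=0$. By Cauchy's theorem, $\langle(x-z)^nZ\rangle$ equals $M_n$ for $n\ge0$ and vanishes for $n<0$. Writing $\simeq$ for equality up to $O(\|y\|^2)$, we deduce from \eqref{linM} that
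\[
Z\simeq\delta\kappa+r\,\Pi_-\big((2-|D|)h+\partial_\theta\psi\big).
\]
With $\widetilde F=F+\Re(\widehat b_0w)$ we also have $V(x)\partial_\theta x\simeq r(\partial_\theta\widetilde F+i|D|\widetilde F)$. The jump relation gives $\ov U\partial_\theta x=Z+V(x)\partial_\theta x-\gamma/2$. Since $\mathbf H|D|=-\partial_\theta$ and $\mathbf H\partial_\theta=|D|$, we find
\begin{align*}
\Re\big(\ov U\partial_\theta x\big)&\simeq\tfrac12(r^2+\delta\kappa)+r\big(h-\tfrac12|D|h+\partial_\theta\widetilde F\big),\\
\Im\big(\ov U\partial_\theta x\big)&\simeq r\big(-\tfrac12\partial_\theta h-\mathbf Hh-\tfrac12|D|\psi+|D|\widetilde F\big).
\end{align*}
Moreover $\Re(\ov{\partial_tx}\,\partial_\theta x)\simeq r\partial_\theta\Xi$ and $|\partial_\theta x|^2\simeq r^2+2rh$, so that
\[
T\simeq\frac12+\frac{\delta\kappa}{2r^2}+\frac1r\Big(-\tfrac12|D|h+\partial_\theta\widetilde F-\partial_\theta\Xi\Big).
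\]
The linearized equations are therefore
\begin{align*}
\partial_th+\Xi&=-\tfrac12\partial_\theta h-\mathbf Hh-\tfrac12|D|(\psi-2\widetilde F),\\
\partial_t\psi&=-\tfrac12|D|h-\tfrac12\partial_\theta(\psi-2\widetilde F)-\partial_\theta\Xi.
\end{align*}
On the modes $\pm1$, the first equation says that $\Xi$ equals the corresponding part of $-\frac12(\psi-2\widetilde F)$. This means $\dot z=p+\ov{\widehat b_0}$, and the second equation then gives $\dot p=0$. The remaining modes give $\dot v=A(h,\chi-2F)$.

{\bf(ii)} By \eqref{linM}, $\|\widehat M\|$ is bounded by the right-hand side of the claimed inequality. It remains to use \eqref{incident} in \eqref{defF}, with $r_*\le d/(2e)$.

{\bf(iii)} On the mode $m\ge2$ the operator $A$ is the matrix
\[
-\frac i2(m-1)\,{\rm Id}+S_m,\qquad S_m=\frac12\begin{pmatrix}i&-m\\-m&-i\end{pmatrix},\qquad S_m^2=\nu_m^2\,{\rm Id},\quad \nu_m=\frac12\sqrt{m^2-1}.
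\]
The negative modes are obtained by conjugation. We have $\nu_m-\frac12\ge m/6$, and the spectral projections $\frac12({\rm Id}\pm S_m/\nu_m)$ are bounded uniformly in $m$. Hence each mode of $\dot v=Av+f$ has exactly one solution $v_m$ of growth $O(e^{\beta|t|})$, and
\[
m\,|v_m(t)|\le C\int_\RR m\,e^{-\nu_m|s|}\,|f_m(t-s)|\,ds.
\]
Since $\int_\RR m\,e^{-(\nu_m-\beta)|s|}ds\le12$, this gives the bound required in (H). The contribution of $|s|\ge1$ to the weighted coefficient is $O(e^{-m/6})$. Also, the Fourier series of $f$ converges in $Y$ uniformly on compact time intervals. Thus the series of $v$ converges in $X$ locally uniformly in time. So $v$ is continuous in $X_*^2$, and it is $C^1$ in $Y_*^2$ by the equation.
\end{proof}

\subsection{Relationship between the motion of the centers and the shapes}
We call \emph{symmetry} a rotation about the origin which preserves $\cS$, combined with a relabeling of vortices having the same $(r_j,\kappa_j)$ and with translations of the $z_j$ by periods. Symmetries preserve \eqref{contour} and act isometrically on $(z,p,v)$.

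\begin{proposition}\label{prop-slow}
There exists $r_*>0$, depending only on $\cS$ and $\cZ$, with the following property. Fix radii in $(0,r_*]$, numbers $\kappa_j$ as above and $B>0$, and let $\mathcal U=\cZ\times\{q\in\CC^N:|q|<B\}$. For all small $|\delta|$ there are a vector field $\cV^\delta$ on $\mathcal U$ and a map $v^\delta:\mathcal U\to X_*^{2N}$, both of class $C^3$ in $(z,q,\delta)$, such that:
\begin{enumerate}[(i)]
\item We have $v^\delta=O(\delta)$. For $\delta\ne0$, every integral curve $(z,q)(\tau)$ of $\cV^\delta$ gives a solution of \eqref{contour} through
\[
\tau=\delta t,\qquad p=\delta q,\qquad v=v^\delta(z,q).
\]
\item The field $\cV^0$ is the rigid disc system \eqref{rigid}.
\item The field $\cV^\delta$ has a first integral $E^\delta$, and in the plane two more, $I^\delta$ and $L^\delta$. They are $C^3$ in $(z,q,\delta)$ and reduce to \eqref{rigidE} and \eqref{rigidIL} for $\delta=0$.
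\item If a compact group of symmetries preserves $\cZ$, then $\cV^\delta$, $v^\delta$ and $I^\delta$ can be taken equivariant, and $E^\delta$ and $L^\delta$ invariant.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: the invariant manifold.}
We add the equation $\dot\delta=0$ to \eqref{evol}. We regard the result as a perturbation of
\[
\dot z=p,\qquad\dot p=0,\qquad\dot\delta=0,\qquad\dot v_j=Av_j,
\]
and call the perturbation $g$. The part acting on $c=(z,p,\delta)$ is nilpotent. By Proposition \ref{prop-lin}-(iii), Lemma \ref{lem-center} is available with $k=5$, and its constants $\ell$ and $K_0$ depend only on $N$.

We measure $\delta$ in the unit $r_*^2/(1+|\kappa|)$, which does not change the unperturbed system. Then, by Proposition \ref{prop-lin}-(ii), the part of $g$ which is linear in $y$ has norm at most $Cr_*^2$. Take for $\cZ'$ the set of points within a small fixed distance of $\cZ$. Let $\zeta_0$ be a smooth function supported in $\cZ'$ and equal to $1$ on $\cZ$. Let $\zeta$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Both take values in $[0,1]$. Put
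\[
\widetilde g=\zeta_0(z)\,\zeta\big(|(\delta,p)|/\varrho\big)\,\zeta\big(\|v\|_X/\varrho\big)\,g.
\]
Since $g(z,0)=0$, for small $\varrho$ we have
\[
\operatorname{Lip}\widetilde g\le Cr_*^2+C'\varrho,\qquad \sup\|\widetilde g\|\le(Cr_*^2+C'\varrho)\varrho,
\]
where $C$ depends only on $\cS$ and $\cZ$, while $C'$ may depend on all the data except $\varrho$. On $\{\|v\|_X<\varrho\}$ the map $\widetilde g$ is $C^5$ with bounded derivatives. We choose first $r_*$ and then $\varrho$ so small that Lemma \ref{lem-center} applies.

We obtain a $C^5$ invariant graph $v=\Psi(z,p,\delta)$ with $\|\Psi\|_X<\varrho$. Over $\{z\in\cZ,\ |(\delta,p)|<\varrho\}$ the cutoffs equal $1$, so there its trajectories solve \eqref{contour}. The points $y=0$ are equilibria, whence $\Psi(z,0,0)=0$. In the situation of (iv) we take $\zeta_0$ invariant. The symmetries then preserve the set of solutions with bounded $v$, so $\Psi$ is equivariant. All the objects defined below inherit this property.

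\smallskip
{\bf Step 2: extension to $\delta=0$.}
Set $v^\delta(z,q)=\Psi(z,\delta q,\delta)$. Then $v^\delta=\delta\,\widetilde v(z,q,\delta)$ with $\widetilde v$ of class $C^4$, and $y=O(\delta)$ on the graph. By \eqref{evol}, $\dot z$ and $\dot p$ are $C^5$ functions of $(z,q,\delta)$ of sizes $O(\delta)$ and $O(\delta^2)$ respectively. The apparent singularity of
\[
\cV^\delta=\big(\delta^{-1}\dot z,\ \delta^{-2}\dot p\big)
\]
is therefore removable, and $\cV^\delta$ is $C^3$ across $\delta=0$. This proves (i).

Along the trajectories, $\dot v=\delta^2D_{z,q}\widetilde v\cdot\cV^\delta=O(\delta^2)$. Since $A$ is an isomorphism from $X_*^2$ to $Y_*^2$, the last equation in \eqref{evol} yields
\begin{equation}\label{slaving}
h_j=O(\delta^2),\qquad\chi_j=2F_j+O(\delta^2).
\end{equation}
Inserting \eqref{slaving} and \eqref{defF} in \eqref{linM}, we get $\widehat M_{j,n}=-ir_j^{2n}\,\ov{\widehat b_{j,n-1}}$ for $n\ge2$, up to an error $O(\delta^2)$ in the norm \eqref{moments}. By the uniqueness in \eqref{rigidM},
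\begin{equation}\label{limitM}
M=\delta M^0(z,q)+O(\delta^2),\qquad b=\delta b^0(z,q)+O(\delta^2).
\end{equation}
These expansions can be differentiated in $(z,q)$, because $M$ is $C^5$ in $(z,q,\delta)$.

The first equation in \eqref{evol} now gives the first equation in \eqref{rigid} at $\delta=0$. Dividing \eqref{impulse} by $\delta^2$ and letting $\delta\to0$, we obtain
\[
\kappa_j\frac{dz_j}{d\tau}+ir_j^2\frac{dq_j}{d\tau}
=\kappa_j\ov{b^0_{j,0}}-ir_j^2\,\ov{b^0_{j,1}q_j}+i\sum_{n\ge2}r_j^{2n}\,b^0_{j,n-1}\ov{b^0_{j,n}}.
\]
This is the second equation in \eqref{rigid}, and (ii) follows.

\smallskip
{\bf Step 3: first integrals.}
The self-energy $\cE_0(\omega_j)$ does not depend on $z_j$, and it is analytic in $y$. Indeed, pull $\omega_j$ back to the closed unit disc by $\Phi(sw)=z_j+sR_jw$. It becomes the measure $2R_j^2\,s\,ds\,d\theta$ in the disc plus $\gamma_jd\theta$ on the circle. The kernel becomes
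\[
\log|\xi-\xi'|+\log\Big|\frac{\Phi(\xi)-\Phi(\xi')}{\xi-\xi'}\Big|,
\]
and the last term is analytic in $h_j$ with values in bounded functions.

The derivative of $\cE_0(\omega_j)$ with respect to $h_j$ at $y=0$ is a rotation invariant linear form on $X_*$, so it is zero. By \eqref{slaving}, replacing $h_j$ by $0$ thus changes $\cE_0(\omega_j)$ by $O(\delta^3)$. For $h_j=0$, the measure $\omega_j$ is the vorticity of \eqref{core} plus the density $\delta\kappa_j+r_j\partial_\theta\psi_j$ on the circle. The logarithmic potential of the former vanishes on the circle, so there is no cross term. Using $-\log|e^{i\theta}-e^{i\theta'}|=\sum_{n\ge1}n^{-1}\cos n(\theta-\theta')$, we get
\[
\cE_0(\omega_j)=\text{const}+\frac{\delta^2}2\Big(-\kappa_j^2\log r_j+\sum_{n\ge1}\frac{|M^0_{j,n}|^2}{n\,r_j^{2n}}\Big)+O(\delta^3).
\]
With \eqref{split} and \eqref{limitM}, this gives $\cE=e_0+\delta^2(e_1+E^0)+O(\delta^3)$ for two constants $e_0$ and $e_1$. We set $E^\delta=\delta^{-2}(\cE-e_0)-e_1$.

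In the plane we set $I^\delta=\delta^{-1}\sum_j(\delta\kappa_jz_j+M_{j,1})$. Moreover,
\[
\frac1{2\pi}\int|x|^2d\omega=\sum_j\Big(\delta\kappa_j|z_j|^2+2\Re(\ov{z_j}M_{j,1})+\frac1{2\pi}\int|x-z_j|^2d\omega_j\Big).
\]
By \eqref{slaving} and \eqref{limitM} this equals $l_0+\delta(l_1+L^0)+O(\delta^2)$ for two constants $l_0$ and $l_1$, and we define $L^\delta$ accordingly. The three functions are $C^3$ by Taylor's formula. They are conserved for $\delta\ne0$ by Lemma \ref{lem-weak}, and for $\delta=0$ by continuity.
\end{proof}

\section{Existence of horseshoes}\label{sec-chaos}

In this section a dot denotes $d/d\tau$. We shall apply \eqref{rigid} to a disc of radius $\EE$ with $\kappa=2\EE^2$. When $\EE=0$ it no longer acts on the other vortices, and we study its motion first.

\subsection{The restricted problem}
Let $n=\pm2$ and $\sigma\in\RR$. On an annulus $\mathcal A=\{\frac12<|x|<B_0\}$ consider
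\begin{equation}\label{Lambda}
\Lambda_\mu(x)=\log x+\tfrac12\mu^2x^n+O(\mu^3),
\end{equation}
where $\Lambda_\mu-\log$ is holomorphic in $x$ and smooth in $(x,\mu)$. Put $\Lambda(\tau,x)=\Lambda_\mu(e^{-i\sigma\tau}x)$ and $W=-i\Lambda'$, the prime being the derivative in $x$. The restricted problem, for $(z,q)\in\mathcal A\times\CC$, is
\begin{equation}\label{restricted}
\dot z=q+\ov{W(\tau,z)},\qquad\dot q=2iq-\ov{W'(\tau,z)\,q}.
\end{equation}
It is autonomous in the rotating variables $e^{-i\sigma\tau}(z,q)$. Define
\[
H=\tfrac12|q|^2+\Re(Wq)-2\Re\Lambda,\qquad\lambda=\Im(\ov zq)-|z|^2+1.
\]
Direct differentiation gives
\begin{equation}\label{lambdadot}
\dot\lambda=\Im\big((zW)'q\big)-2\Re(zW),\qquad\dot H=\sigma\dot\lambda.
\end{equation}
Hence $J=H-\sigma\lambda$ is a first integral. We use the coordinates $(\rho,\eta,\varphi,\lambda)$ given by
\[
z=\rho\,e^{i(\varphi+\sigma\tau)},\qquad\ov zq=\rho\eta+i(\lambda-1+s),\qquad s=\rho^2.
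\]

For $\mu=0$ we have $W=-i/x$, and $H$ becomes
\[
H_0=\tfrac12\eta^2+\mathcal W,\qquad\mathcal W=\frac{(\lambda+s)^2-1}{2s}-\log s.
\]
The system is then integrable:
\[
\dot\rho=\eta,\qquad\dot\eta=-\partial_\rho\mathcal W,\qquad\dot\lambda=0,\qquad\dot\varphi=\partial_\lambda J=1+\frac\lambda s-\sigma.
\]
We compute
\[
\partial_s\mathcal W=\frac{(s-1)^2-\lambda^2}{2s^2}.
\]
So for $-1<\lambda<0$ the potential has a nondegenerate maximum at $s_0=1+\lambda$ and a minimum at $1-\lambda$, and it tends to $+\infty$ as $s\to\infty$. The saddle has a homoclinic loop, on which $s_0<s\le s_1$. The angular velocity of $z$ at the saddle is
\[
\Omega=\frac{1+2\lambda}{1+\lambda}.
\]
Let $(z^0,q^0)(\tau)$ be the solution of \eqref{restricted} with $\mu=0$ that describes this loop and satisfies $z^0(0)=\sqrt{s_1}$. For $\lambda=-\frac12$ we have $\Omega=0$, and $z^0$ turns through a finite total angle $\Theta$.

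\begin{lemma}\label{lem-angle}
We have $\pi<\Theta<2\pi$.
\end{lemma}

\begin{proof}
Let $\lambda=-\frac12$ and write $2s=e^\xi$. On the loop the angular velocity is $1-e^{-\xi}$, and
\[
\dot s^2=8s\big(\mathcal W(s_0)-\mathcal W(s)\big)=(e^\xi-1)^2Q(\xi),\qquad
Q(\xi)=-1+4\,\frac{\xi e^\xi-e^\xi+1}{(e^\xi-1)^2}.
\]
Therefore
\[
\Theta=\int_0^{\xi_1}\frac{d\xi}{\sqrt{Q(\xi)}},
\]
where $\xi_1$ is the first positive zero of $Q$. Put $a_k=4\pi^2k^2$, so that $\sum_{k\ge1}a_k^{-1}=\frac1{24}$. Differentiating the expansion
\[
\frac\xi{e^\xi-1}=1-\frac\xi2+\sum_{k\ge1}\frac{2\xi^2}{\xi^2+a_k},
\]
we obtain
\[
Q(\xi)=1-16\,\xi\sum_{k\ge1}\frac{a_k}{(\xi^2+a_k)^2},\qquad
-Q'(\xi)=16\sum_{k\ge1}\frac1{a_k}\,\frac{1-3\xi^2/a_k}{(1+\xi^2/a_k)^3}.
\]
For $0\le\xi\le2$ we have $\xi^2/a_k\le\pi^{-2}<0.102$. The last fraction then exceeds $\frac12$, so $-Q'\ge\frac13$ on $[0,2]$. Furthermore,
\[
Q(\log5)=\tfrac54\log5-2>0,\qquad Q(2)=-1+\frac{4(e^2+1)}{(e^2-1)^2}<0.
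\]
Thus $\log5<\xi_1<2$. Since $(1-Q(\xi))/\xi$ is decreasing, on $[0,\xi_1]$ we have
\[
\tfrac13(\xi_1-\xi)\le Q(\xi)\le1-\xi/\xi_1.
\]
Consequently $\pi<2\log5<2\xi_1\le\Theta\le2\sqrt{3\xi_1}<2\sqrt6<2\pi$.
\end{proof}

\begin{proposition}\label{prop-mel}
There exist $B_0$ and an unbounded set $\Sigma\subset(1,\infty)$ with the following property. Suppose that $n=2$ and $\sigma=0$, or that $n=-2$ and $\sigma\in\Sigma$. Then for every small $\mu>0$ the system \eqref{restricted}, written in the rotating variables, has a hyperbolic periodic orbit with a transverse homoclinic orbit in some level set $\{J=c\}$. On both orbits $z\in\mathcal A$ and $\partial_\lambda J\ne0$.
\end{proposition}

\begin{proof}
We use Melnikov's method on a level set, as in \cite{HoM}.

\smallskip
{\bf Step 1: the Melnikov integral.}
By \eqref{Lambda},
\[
H=H_0+\mu^2\Re\big(e^{-in\sigma\tau}G\big)+O(\mu^3),\qquad G(z,q)=-\Big(1+\frac{inq}{2z}\Big)z^n.
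\]
From \eqref{lambdadot} we obtain, up to $O(\mu^3)$,
\[
\dot\lambda=-\mu^2\Re\big(in\,e^{-in\sigma\tau}G\big),\qquad
\dot H_0=-\mu^2\Re\big(e^{-in\sigma\tau}\dot G\big),
\]
where $\dot G$ is the derivative along the flow with $\mu=0$. Given one of the loops, with its constant $\Omega$, set $K=H_0-\Omega\lambda$. The differential of $K$ vanishes on the circle of saddles, and
\begin{equation}\label{Kdot}
\dot K=-\mu^2\Re\big(e^{-in\sigma\tau}(\dot G-in\Omega G)\big)+O(\mu^3).
\end{equation}
This leads us to define
\[
\mathfrak m_n(\lambda,\sigma)=\int_\RR e^{-in\sigma\tau}\,(\dot G-in\Omega G)\big(z^0(\tau),q^0(\tau)\big)\,d\tau.
\]
The function $\dot G-in\Omega G$ vanishes on the circle of saddles. So the integrand decays exponentially, locally uniformly in $\lambda\in(-1,0)$. It follows that $\mathfrak m_n$ is continuous in $(\lambda,\sigma)$ and analytic in $\sigma$.

For $\lambda=-\frac12$ and $\sigma=0$, the integral is the difference of the limits of $G$ at $\pm\infty$. At these limits $|z|^2=\frac12$ and $\ov zq=-i$, so that $G=-(n+1)z^n$. By Lemma \ref{lem-angle},
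\[
\big|\mathfrak m_n(-\tfrac12,0)\big|=2^{1-n/2}\,|n+1|\,|\sin\Theta|\ne0,\qquad n=\pm2.
\]
Fix $\lambda_*\in(-\frac12,0)$ so close to $-\frac12$ that $\mathfrak m_{\pm2}(\lambda_*,0)\ne0$. From now on we use the corresponding loop, and we fix $B_0>\sqrt{s_1}$. By analyticity, the set
\[
\Sigma=\{\sigma>1:\ \mathfrak m_{-2}(\lambda_*,\sigma)\ne0\}
\]
is the complement of a discrete subset of $(1,\infty)$.

\smallskip
{\bf Step 2: splitting of the invariant manifolds.}
On the closed loop, $0<\Omega\le1+\lambda_*/s<1$. In both cases of the statement we thus have $\sigma\ne\Omega$ and $\dot\varphi=\partial_\lambda J\ne0$ there. Let $c$ be the value of $J$ on the loop for $\mu=0$. For small $\mu$, the level set $\{J=c\}$ is, near the loop and its rotations, a graph over $(\rho,\eta,\varphi)$. Taking $\varphi$ as time, we get a periodic planar system which is smooth in $\mu$ and has no term linear in $\mu$. For $\mu=0$ it is autonomous, with a hyperbolic saddle and a homoclinic loop. The saddle continues to a hyperbolic periodic orbit.

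For each $\varphi_0$, the unstable and stable manifolds of this orbit first meet the segment $\{\varphi=\varphi_0,\ \eta=0,\ s\text{ near }s_1\}$ of the level set at points $\mathbf x^u$ and $\mathbf x^s$, which are smooth in $(\varphi_0,\mu)$. The function $K$ is a coordinate on this segment. Indeed, for $\mu=0$ we have $K=c+(\sigma-\Omega)\lambda$ on the level set, and $d\lambda/d\rho=-\partial_\rho\mathcal W/\partial_\lambda J\ne0$ at the turning point.

Parametrize by $\varphi$ the half orbits through $\mathbf x^u$ and $\mathbf x^s$ that approach the periodic orbit. By the stable manifold theorem they have expansions $\mathbf x_0+\mu^2\mathbf x_1^{u,s}+O(\mu^3)$ with $\mathbf x_1^{u,s}$ bounded, where $\mathbf x_0$ corresponds to the solution $e^{i\varphi_0}(z^0,q^0)$. The coefficient of $\mu^2$ in $K$ is $dK(\mathbf x_0)\mathbf x_1^{u,s}$. It tends to zero at the infinite end of each half orbit, and its derivative is given by \eqref{Kdot}. Integrating, we find
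\[
K(\mathbf x^u)-K(\mathbf x^s)=-\mu^2\Re\big(e^{in\varphi_0}\,\mathfrak m_n(\lambda_*,\sigma)\big)+O(\mu^3).
\]
The left-hand side is smooth in $(\varphi_0,\mu)$, and the coefficient of $\mu^2$ has simple zeros in $\varphi_0$. After division by $\mu^2$, the implicit function theorem gives a simple zero for every small $\mu>0$. Such a zero is a transverse homoclinic point.
\end{proof}

\subsection{Proof of the Main Theorem-(i)}
The Weierstrass function $\wp$ of the torus takes three distinct values at the half periods. Choose a half period $a$ with $\wp(a)\ne0$. The function $\cG(x)-\cG(x-a)$ is even and harmonic away from its poles. Near the origin,
\[
\cG(x)-\cG(x-a)=\text{const}+\Re\big(\log x+\tfrac12\wp(a)x^2+O(x^4)\big).
\]
The statement to be proved is invariant under rotations and dilations of the torus. We may thus assume that $\wp(a)=\mu^2$, with $\mu>0$ as small as we wish; the torus then has size of order $1/\mu$. On $\mathcal A$ we have
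\[
\cG(x)-\cG(x-a)=\text{const}+\Re\Lambda_\mu(x),
\]
where $\Lambda_\mu(x)-\log x$ is a fixed even holomorphic function of $\mu x$. So \eqref{Lambda} holds with $n=2$. We fix $\mu$ small enough for Proposition \ref{prop-mel} to apply with $\sigma=0$.

Take $N=4$ and
\[
r_1=r_2=r_3=r_4=\EE,\qquad\kappa=(1,\ 2\EE^2,\ 2\EE^2,\ -1-4\EE^2),
\]
\[
\cZ=\big\{|z_1|<\tfrac18,\ \ z_2,z_3\in\mathcal A,\ \ |z_2+z_3|<\tfrac18,\ \ |z_4-a|<\tfrac18\big\}.
\]
We apply Proposition \ref{prop-slow}, with $B$ large, to the group generated by the exchange of the labels $2$ and $3$ and by the half turn
\[
(z_1,z_2,z_3,z_4)\mapsto(-z_1,-z_3,-z_2,2a-z_4).
\]
The fixed set of the half turn is invariant under $\cV^\delta$. It is given by
\[
z_1=0,\quad z_4=a,\quad q_1=q_4=0,\quad(z_2,q_2)=-(z_3,q_3)=(z,q).
\]

On this set the rigid disc system is analytic in $\EE^2$ up to $\EE=0$. By \eqref{rigidM}, the only moments that survive at $\EE=0$ are those of the point vortices of strengths $1$ and $-1$ at $0$ and $a$. So for $\EE=0$ the system is \eqref{restricted}. The terms of order $\EE^2$ in $M^0$ are
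\[
M^0_{2,0}=M^0_{3,0}=2\EE^2,\qquad M^0_{2,1}=-M^0_{3,1}=i\EE^2q,
\]
together with the correction $-4\EE^2$ to $M^0_{4,0}$. At order $\EE^2$ this correction adds a constant to $\cE_{\rm int}$. Each of the vortices $2$ and $3$ adds, up to a constant,
\[
-2\EE^2\Re\Lambda(z)-\Re\big(\Lambda'(z)\,i\EE^2q\big)=\EE^2\big(\Re(Wq)-2\Re\Lambda\big).
\]
Hence \eqref{rigidE} gives, for two constants $c_0$ and $c_1$,
\[
E^0=c_0+c_1\EE^2+2\EE^2H(z,q)+O(\EE^4).
\]
Thus $J^{\EE,\delta}=(E^\delta-c_0-c_1\EE^2)/(2\EE^2)$ is a first integral, and $J^{\EE,0}$ extends analytically to $\EE=0$, where it equals $J$.

Since $\partial_\lambda J\ne0$ near the two orbits of Proposition \ref{prop-mel}, the level sets $\{J^{\EE,\delta}=c\}$ are graphs over a fixed open set in the variables $(\rho,\eta,\varphi)$. The induced vector fields converge in $C^2$ when $\delta\to0$ with $\EE$ fixed, and then when $\EE\to0$. We use the persistence statement of Lemma \ref{lem-smale} twice, first to fix $\EE>0$ and then to fix $\delta>0$. The resulting level set contains a hyperbolic periodic orbit of $\cV^\delta$ with a transverse homoclinic orbit.

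The exchange of the labels $2$ and $3$ acts freely by $(z,q)\mapsto(-z,-q)$ and does not change the vorticity. The two orbits project to orbits of the same kind in the quotient. There Lemma \ref{lem-smale} provides a compact invariant set carrying a horseshoe flow. Let $\cK$ be its image under the map which associates with $(z,q)$ the vorticity \eqref{ansatz} given by Proposition \ref{prop-slow}-(i). This map is continuous. By \eqref{median} it is injective on the quotient, so it is a homeomorphism onto $\cK$.

The trajectories of the invariant set stay in $\mathcal U$ for all times. By Proposition \ref{prop-slow}-(i) and Lemma \ref{lem-weak}, they give global weak solutions with the local energy equality. For small $\delta$ the contours are $C^2$ close to circles, hence strictly convex. Finally, by Abramov's formula, a suspension of the full shift on two symbols has entropy at least $\log2$ divided by the maximum of the roof function. \qed

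\subsection{Proof of the Main Theorem-(ii)}
In the plane, the perturbation comes from the free gyration of the strong vortex. Take $N=2$ and $\cZ=\{|z_1|<\frac14,\ z_2\in\mathcal A\}$, and let $r_*$ be given by Proposition \ref{prop-slow}. Choose $\sigma\in\Sigma$ with $\sigma^{-1/2}\le r_*$, and set
\[
r_1=\sigma^{-1/2},\qquad r_2=\EE<r_1,\qquad\kappa=(1,2\EE^2).
\]
We apply Proposition \ref{prop-slow}, with $B$ large, to the group of rotations, and we write $(z,q)=(z_2,q_2)$.

The rigid disc system is analytic in $\EE^2$ up to $\EE=0$. For $\EE=0$ the first disc satisfies $\dot z_1=q_1$ and $\dot q_1=i\sigma q_1$. On the set where $I^0=z_1+iq_1/\sigma$ vanishes, we may thus take $z_1=\mu e^{i\sigma\tau}$, and then $M^0_{1,1}=-z_1$. The second disc obeys \eqref{restricted} with
\[
\Lambda_\mu(x)=\log(x-\mu)+\frac\mu{x-\mu}=\log x+\frac{\mu^2}{2x^2}+O(\mu^3).
\]
This is \eqref{Lambda} with $n=-2$. We fix $\mu\in(0,\frac14)$ small enough for Proposition \ref{prop-mel}.

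For $\EE>0$, formula \eqref{rigidIL} reads
\[
I^0=z_1+\frac{iq_1}\sigma+\EE^2(2z+iq),\qquad
L^0=\Big|z_1+\frac{iq_1}\sigma\Big|^2-\frac{|q_1|^2}{\sigma^2}-2\EE^2(\lambda-1).
\]
The equation $I^0=0$ determines $q_1=i\sigma z_1+O(\EE^2)$. On this set,
\[
L^0=-\frac{|q_1|^2}{\sigma^2}-2\EE^2(\lambda-1)+O(\EE^4),\qquad
E^0=\frac{|q_1|^2}{2\sigma}+\EE^2H+O(\EE^4).
\]
The second expansion is obtained as on the torus, and $H$ is computed with $\Lambda=\log(x-z_1)+z_1/(x-z_1)$. Consider on $\{I^\delta=0\}$ the first integral
\[
J^{\EE,\delta}=\EE^{-2}\big(E^\delta+\tfrac\sigma2L^\delta\big)-\sigma.
\]
For $\delta=0$ the terms in $|q_1|^2$ cancel. So $J^{\EE,0}$ extends analytically to $\EE=0$, where it equals $H-\sigma\lambda$. At $\EE=0$ we also have $L^0=-|z_1|^2$.

We represent the quotient by rotations by the slice where $z_1$ is real and positive. In it we consider the invariant set
\[
I^\delta=0,\qquad L^\delta=-\mu^2,\qquad J^{\EE,\delta}=c.
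\]
For $\delta=\EE=0$ these equations determine $q_1$, $z_1$ and $\lambda$ in turn, each with an invertible derivative. The induced flow in $(\rho,\eta,\varphi)$ is then the one of Proposition \ref{prop-mel}. By the implicit function theorem and Lemma \ref{lem-smale}, we can fix first $\EE>0$ and then $\delta>0$ so that this three-dimensional manifold persists and contains a compact invariant set carrying a horseshoe flow.

The preimage of this set in $\mathcal U$ is compact and invariant under $\cV^\delta$ and under rotations. Let $\cK$ be the corresponding set of vorticities. The two patches have different areas, so by \eqref{median} this correspondence is a homeomorphism, and it commutes with rotations. As on the torus, the orbits are global weak solutions made of coated patches. Their supports stay in a fixed disc because $\cZ$ is bounded. The entropy of the flow on $\cK$ is at least that of its factor $\cK/SO(2)$, which is positive. \qed

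\end{document}
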